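\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,geometry,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}

\title{Interfacial wetting in the Blume--Capel model and other planar ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
When three or more phases of a spin system coexist, the interface between two of them may be wetted by the others. We find the scaling limit of such an interface for nearest neighbor ferromagnets on $\Z^2$ with convex interactions at low temperature. If $k+1$ phases coexist and the boundary condition puts the two extreme ones in contact, then the interface splits into $k$ walls, which converge under diffusive scaling to $k$ Brownian bridges conditioned not to intersect. No symmetry between the phases is assumed. For the Blume--Capel model, this shows that the plus and minus phases in a box of size $n$ are separated by a layer of zeros whose width is of order $\sqrt n$ and follows a Brownian excursion. We also compute the finite-size scaling function of the interfacial adsorption, which displays the exponents $1/2$ and $1/3$ predicted by Selke, Huse and Kroll.
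\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Interfacial wetting}

An interface between two phases is said to be \emph{wetted} if a thick layer of a third phase forms inside it. The standard lattice example is the \emph{Blume--Capel model}, whose spins take the values $+1$, $0$ and $-1$. At low temperature it has a first-order transition line, along which three phases coexist, one for each spin value. A direct contact between $+1$ and $-1$ costs more than two contacts with $0$. One therefore expects a plus--minus interface to split into two walls with the zero phase between them.

The effect was studied numerically in \cite{SY83,SHK84}, where it is measured by the \emph{interfacial adsorption}, the excess number of zeros per unit length of interface. Selke, Huse and Kroll \cite{SHK84} treated the two walls as random walks which cannot cross. They predicted that the adsorption grows like $n^{1/2}$ in a system of size $n$ at the transition, and like $\epsilon^{-1/3}$ at distance $\epsilon$ from it. This is a case of the general picture of Fisher \cite{Fis84}, in which any number of parallel domain walls behave as non-intersecting walkers. A field-theoretic derivation for the Blume--Capel model is given in \cite{DS14}.

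Rigorous work on this model has concerned either surface tensions or layers of bounded width. Bricmont and Lebowitz \cite{BL87} discussed wetting by means of low temperature expansions. De Coninck, Messager, Miracle-Sol\'e and Ruiz \cite{DMMR88} showed that the plus--minus surface tension is at least the sum of the two elementary ones. Hryniv and Koteck\'y \cite{HK02} gave a detailed description of the interface in a regime where the zero phase is unstable and the layer has width $O(1)$. To our knowledge, the geometry of the layer on the transition line has remained open at every positive temperature.

The first geometric theorem on interfacial wetting in a lattice spin model is very recent. Dober, Glazman and Ott \cite{DGO25,DGO26} proved that in the planar Potts model with $q>4$, at its transition point, the two boundaries of the disordered layer converge to a pair of non-intersecting Brownian bridges. Their theorem is not perturbative, and it has counterparts for two level lines of the six-vertex model and for the Ashkin--Teller model. Its proof rests on exact couplings between these three models, which are not available in our setting. A related limit theorem for subcritical random-cluster clusters conditioned to be disjoint is due to D'Alimonte \cite{DAl24}. The main difficulty in such problems is that the walls interact through the bulk, and an attractive interaction could bind them together. As stressed in \cite{DGO26}, binding is hard to exclude even at low temperature; see \cite{IST15,IOVW20} for a single interface near a boundary.

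In this paper we solve the Blume--Capel problem at low temperature. We do so as part of a theorem which establishes Fisher's picture for any number of walls, in a general class of ferromagnets. The phases need not be related by a symmetry, so the walls may have different diffusivities. The theorem also covers a window around the coexistence point, in which the limit acquires area tilts.

\subsection{Main results}\label{s:main}

We write $\ii{a,b}=[a,b]\cap\Z$. Fix $k\ge1$ and an interval of integers $S\supseteq\ii{0,k}$, finite or infinite. Given $\beta>0$, an interaction $U:\Z\to[0,\infty)$, a field $h:S\to\R$, a finite set $V\subset\Z^2$ and a boundary condition $\eta$, we consider the measure
\[
\mu^\eta_V(\sigma)=\frac1{Z^\eta_V}\exp\Big(-\beta\sum_{uu'}U(\sigma_u-\sigma_{u'})+\sum_{u\in V}h(\sigma_u)\Big)
\]
on configurations $\sigma:\Z^2\to S$ equal to $\eta$ outside $V$. The first sum is over nearest neighbor edges with at least one endpoint in $V$. If $\eta\equiv j$ we write $\mu^j_V$ and $Z^j_V$. We let $\partial V$ be the set of edges between $V$ and $V^c$, and we call a finite set $V$ \emph{simple} if $V^c$ is connected. We make two assumptions.

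\begin{assumption}\label{a1}
The function $U$ is even and convex, with $U(0)=0$ and $U(1)=1$.
\end{assumption}

\begin{assumption}\label{a2}
We have $|h|\le1$, and $Z^i_V\le e^{|\partial V|}Z^j_V$ for all $i,j\in S$ and all simple $V$.
\end{assumption}

The second assumption says that all the phases coexist. It is trivially true if $S=\Z$ and $h=0$, which includes the solid-on-solid and discrete Gaussian models. If $S$ is finite and $\beta$ is large, there is a field $h$ satisfying it, and this field is unique up to an additive constant. This is a basic fact of Pirogov--Sinai theory, and we include the short proof in the Appendix. For bounded $g:S\to\R$ we let $\rho_j(g)=\lim_{V\uparrow\Z^2}\mu^j_V(g(\sigma_0))$ be the mean of $g$ in phase $j$; see Lemma \ref{l:additive}.

We work in the box $\Lambda=\Lambda_n=\ii{1,n-1}\times\ii{-n,n}$. The \emph{Dobrushin boundary condition} equals $0$ at the sites $(x,y)$ with $y>0$ and equals $k$ at those with $y\le0$. For $j\in\ii{1,k}$ and $x\in\ii{0,n}$, we locate the $j$th wall by its two envelopes
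\begin{align*}
L_j^+(x)&=\max\{y:(x,y)\text{ is joined to }\Lambda^c\text{ by a path on which }\sigma\ge j\},\\
L_j^-(x)&=\min\{y:(x,y)\text{ is joined to }\Lambda^c\text{ by a path on which }\sigma<j\}.
\end{align*}
Paths are nearest neighbor paths unless we say otherwise, and they may consist of one site. We define $f^{n,\pm}\in C([0,1],\R^k)$ by $f^{n,\pm}_j(x/n)=n^{-1/2}L^\pm_j(x)$ and linear interpolation.

Let $\mathcal G$ be the space of differences of bounded nondecreasing functions on $S$. If $S$ is finite, it contains all functions. For $g\in\mathcal G$ and $f\in C([0,1],\R^k)$ we put
\begin{equation}\label{e:An}
\begin{split}
A_n(g)&=n^{-3/2}\sum_{(x,y)\in\Lambda}\Big(g(\sigma_{(x,y)})-\rho_0(g)\one_{y>0}-\rho_k(g)\one_{y\le0}\Big),\\
\mathcal A(g,f)&=\sum_{j=1}^k\big(\rho_j(g)-\rho_{j-1}(g)\big)\int_0^1f_j(t)\,dt.
\end{split}
\end{equation}

We now describe the limit. Given $v_1,\dots,v_k>0$ and $\alpha_1>\dots>\alpha_k$, let $Q^\alpha$ consist of $k$ independent Brownian bridges on $[0,1]$, the $j$th going from $\alpha_j$ to $\alpha_j$ with diffusion parameter $v_j$, conditioned not to intersect. The \emph{Brownian watermelon} $\mathcal L$ is the weak limit of $Q^\alpha$ as $\alpha\to0$. In Lemma \ref{l:melon} we check that it exists and that its curves are strictly ordered on $(0,1)$. We write $\mathcal L^g$ for the ensemble whose law has density proportional to $e^{\mathcal A(g,\cdot)}$ with respect to that of $\mathcal L$. Our primary result is the following.

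\begin{theorem}\label{t:main}
There is $\beta_0=\beta_0(k)$ with the following property. If $\beta\ge\beta_0$ and Assumptions \ref{a1} and \ref{a2} hold, then there are $v_1,\dots,v_k>0$ such that for every $g\in\mathcal G$, in the model on $\Lambda_n$ with the Dobrushin boundary condition and field $h+n^{-3/2}g$,
\[
(f^{n,+},f^{n,-})\Longrightarrow(\mathcal L^g,\mathcal L^g)
\]
in the uniform topology. Moreover, $\ex[A_n(g')]\to\ex[\mathcal A(g',\mathcal L^g)]$ for all $g'\in\mathcal G$. In particular, at coexistence $(g=0)$ the $k$ walls converge to the Brownian watermelon.
\end{theorem}

The Blume--Capel model has spins $s_u\in\{+1,0,-1\}$ and weight
\[
\exp\Big(-\beta\sum_{uu'}(s_u-s_{u'})^2+\Delta\sum_us_u^2\Big).
\]
Setting $\sigma=1-s$ turns it into the case $k=2$, $S=\ii{0,2}$, $U(t)=t^2$. For large $\beta$ we let $\Delta_c(\beta)$ be the value at which the three phases coexist. Let $N_0$ be the number of zeros in $\Lambda_n$. The interfacial adsorption is
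\[
W_n(\Delta)=n^{-1}\big(\langle N_0\rangle^{+-}-\langle N_0\rangle^{++}\big),
\]
where the superscripts refer to the Dobrushin and the all-plus boundary conditions. Let $\rho>0$ be the density of zeros in the zero phase minus their density in the plus phase, both at $\Delta_c$.

\begin{theorem}\label{t:BC}
For the Blume--Capel model with $\beta$ large there is $v>0$ such that the following hold. Here $B$ is a standard Brownian bridge and $\mathbf e$ is an independent standard Brownian excursion.
\begin{enumerate}[label=(\roman*)]
\item At $\Delta=\Delta_c$, the two boundaries of the layer of zeros converge jointly to $\sqrt{v/2}\,(B+\mathbf e,\,B-\mathbf e)$.
\item For every $\lambda\in\R$,
\[
\lim_{n\to\infty}\frac{W_n(\Delta_c+\lambda n^{-3/2})}{\sqrt n}=\Omega(\lambda):=-\frac{d}{d\lambda}\log\ex\exp\Big(-\lambda\rho\sqrt{2v}\int_0^1\mathbf e(t)\,dt\Big).
\]
\item We have $\Omega(0)=\frac12\rho\sqrt{\pi v}$, and $\Omega(\lambda)\sim\frac23\omega_1(v\rho^2)^{1/3}\lambda^{-1/3}$ as $\lambda\to+\infty$, where $-\omega_1$ is the largest zero of the Airy function.
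\end{enumerate}
\end{theorem}

With $\epsilon=\lambda n^{-3/2}$ we have $\sqrt n\,\lambda^{-1/3}=\epsilon^{-1/3}$, so (iii) contains both predicted exponents. The second is obtained by letting $n\to\infty$ and then $\lambda\to\infty$. We do not treat the limit $n\to\infty$ at fixed $\epsilon$, tilted interfaces, or the part of the transition line outside the low temperature regime.

Our proof never estimates the interaction between two walls. We start from $k$ independent systems, each containing a single wall, and we merge them by the cluster swapping of Sheffield \cite{She05}, a refinement of disagreement percolation \cite{vdB93}. This gives an exact rejection sampler for the system with $k$ walls. The key observation is that the sampler accepts when the independent walls are ordered on scale $\sqrt n$, and rejects when they cross on that scale. In the second case acceptance would produce a long defect in a pure phase. This settles the case where the endpoints of the walls are separated by multiples of $\sqrt n$. To let the endpoints collide, we squeeze the system between two separated ones by monotone coupling, as was done for non-crossing random walks in \cite[Section 8]{Ber21} and \cite[Section 3.3]{Ser23}. Expansions are needed only for the pure phases and for a single wall, where we follow the classical methods of \cite{Gal72,Hig79,DKS92}.

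\section{Boundary conditions with several steps}\label{s:steps}

In this section we state our main technical result and deduce Theorems \ref{t:main} and \ref{t:BC} from it. From now on Assumptions \ref{a1} and \ref{a2} are in force and $\beta$ is large in terms of $k$. The letter $C$ denotes a constant which may change from line to line. In counting bounds of the form $C^m$ it is an absolute constant.

\subsection{Monotone coupling}

Convexity of $U$ gives
\begin{equation}\label{e:convex}
U(M-M')+U(m-m')\le U(M-m')+U(m-M')\qquad\text{for }m\le M,\ m'\le M'.
\end{equation}
Indeed, the arguments on the two sides have the same sum, and those on the right are further apart. This is the hypothesis of Holley's inequality \cite{Hol74,Pre74}, which yields the following.

\begin{lemma}\label{l:MCL}
If $\eta^-\le\eta\le\eta^+$, then samples $\sigma^-,\sigma,\sigma^+$ of $\mu_\Lambda^{\eta^-},\mu^\eta_\Lambda,\mu_\Lambda^{\eta^+}$ can be coupled so that $\sigma^-\le\sigma\le\sigma^+$.
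\end{lemma}

For integers $a_1\ge\dots\ge a_k$ we define the boundary condition $\eta[a](x,y)=\#\{j:y\le a_j\}$. It is increasing in $a$, and $\eta[0]$ is the Dobrushin boundary condition. We define $f^{n,\pm}$ and $A_n(g)$ under $\eta[a]$ by the same formulas as before. The functions $f_j^{n,\pm}$ are nondecreasing in $\sigma$, and so is $A_n(g)$ when $g$ is nondecreasing.

\subsection{Main technical result}

For $g_1,\dots,g_m\in\mathcal G$ we abbreviate
\[
X_n=\big(f^{n,+},f^{n,-},A_n(g_1),\dots,A_n(g_m)\big),\qquad X(f)=\big(f,f,\mathcal A(g_1,f),\dots,\mathcal A(g_m,f)\big).
\]
The next theorem is proved in Section \ref{s:swap}.

\begin{theorem}\label{t:sep}
There are $v_1,\dots,v_k>0$ such that the following holds. Suppose that $a^n\in\Z^k$ and $a^n/\sqrt n\to\alpha$, with $\alpha_1>\dots>\alpha_k$. Then under $\mu_\Lambda^{\eta[a^n]}$ we have $X_n\Rightarrow X(Q^\alpha)$, and $\limsup_n\ex\,e^{|A_n(g)|}<\infty$ for every $g\in\mathcal G$.
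\end{theorem}

We first use it to construct the limit.

\begin{lemma}\label{l:melon}
As $\alpha\to0$ with $\alpha_1>\dots>\alpha_k$, the ensemble $Q^\alpha$ converges weakly to an ensemble $\mathcal L$. Almost surely $\mathcal L_1>\dots>\mathcal L_k$ on $(0,1)$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:MCL} and Theorem \ref{t:sep}, $Q^\alpha$ is stochastically increasing in $\alpha$. Adding a constant to all the $\alpha_j$ translates it. Hence if $\|\alpha-\alpha'\|_\infty\le\delta$, the mean functions of $Q^\alpha$ and $Q^{\alpha'}$ differ by at most $\delta$, and there is a coupling with $Q^\alpha\le Q^{\alpha'}+\delta$. In this coupling $\ex|Q_j^\alpha(t)-Q_j^{\alpha'}(t)|\le3\delta$. So as $\alpha\to0$ the means converge uniformly and the finite-dimensional distributions converge.

Conditioning a Gaussian vector on a convex set does not increase the centered fourth moment of a linear functional \cite[Theorem 5.1]{BL76}. We apply this with the ordering imposed at finitely many times and pass to the limit. The centered increment of $Q^\alpha_j$ over $[s,t]$ then has fourth moment at most $3v_j^2|t-s|^2$. Kolmogorov's criterion gives tightness, and thus convergence.

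Fix $t\in(0,1)$ and $j<k$. The density of $Q^\alpha(t)$ at $z$ is proportional to a Gaussian density times the probability that bridges passing through $z$ do not intersect. This probability does not decrease if we add $s\ge0$ to $z_1,\dots,z_j$. Taking for $s$ the multiples of $\delta$ in $[0,1]$, we get
\[
\pr\big(|Q^\alpha(t)|\le R,\ Q_j^\alpha(t)-Q^\alpha_{j+1}(t)\le\delta\big)\le C_{R,t}\,\delta\qquad\text{for }|\alpha|\le1.
\]
So $\mathcal L(t)$ is almost surely strictly ordered. Given its values at $t$ and $1-t$, where $t<1/2$, the ensemble $Q^\alpha$ on $[t,1-t]$ consists of bridges conditioned not to intersect. This conditional law is weakly continuous in strictly ordered endpoints. The same description therefore holds for $\mathcal L$, which proves the last claim.
\end{proof}

\subsection{Proof of Theorems \ref{t:main} and \ref{t:BC}}

\begin{proof}[Proof of Theorem \ref{t:main}]
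We first treat the field $h$, and then the perturbation.

\step1 We show that $X_n\Rightarrow X(\mathcal L)$ under $\mu_\Lambda^{\eta[0]}$. By linearity we may assume that $g_1,\dots,g_m$ are nondecreasing. For $\epsilon>0$ put
\[
a^+_j=(k-j)\lceil\epsilon\sqrt n\rceil,\qquad a^-_j=-(j-1)\lceil\epsilon\sqrt n\rceil,
\]
so that $a^-\le0\le a^+$. Lemma \ref{l:MCL} gives a coupling in which
\begin{equation}\label{e:squeeze}
X_n^-\le X_n\le X_n^+
\end{equation}
coordinatewise, where $X_n^\pm$ are the observables under $\eta[a^\pm]$. By Theorem \ref{t:sep} and Lemma \ref{l:melon}, we can let $\epsilon=\epsilon_n\to0$ so slowly that $X_n^-$ and $X_n^+$ both converge in law to $X(\mathcal L)$. Any subsequential limit of the pair $(X_n^-,X_n^+)$ is ordered and has identically distributed components, so its components are equal. Thus $\|X_n^+-X_n^-\|_\infty\to0$ in probability, and \eqref{e:squeeze} proves the claim.

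\step2 Using \eqref{e:squeeze} with $\epsilon=1$, Theorem \ref{t:sep} and H\"older's inequality, we get $\limsup_n\ex\,e^{|A_n(g)|}<\infty$ under $\mu_\Lambda^{\eta[0]}$ for every $g\in\mathcal G$. Replacing $h$ by $h+n^{-3/2}g$ reweights the measure by $e^{A_n(g)}$. The variables $e^{A_n(g)}$ and $A_n(g')e^{A_n(g)}$ are uniformly integrable, so the theorem follows from Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:BC}]
By the Appendix, the coexistence field may be chosen with $h(0)=h(2)$, and then $\Delta_c=h(0)-h(1)$. The map $s\mapsto-s$, combined with a vertical reflection, exchanges the two walls. Hence $v_1=v_2=:v$. The sum $Q_1^\alpha+Q_2^\alpha$ is then an unconditioned bridge. It is independent of the difference, which is a bridge conditioned to stay positive. As $\alpha\to0$ the difference converges to $\sqrt{2v}\,\mathbf e$ by \cite{DIM77}. This proves (i).

Let $g_0=\one_{\{1\}}$, the indicator of $s=0$. Then $\mathcal A(g_0,\mathcal L)=\rho\sqrt{2v}\int_0^1\mathbf e$, and raising $\Delta$ by $\lambda n^{-3/2}$ amounts to taking $g=-\lambda g_0$. Theorem \ref{t:main} gives
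\[
n^{-3/2}\big(\langle N_0\rangle^{+-}-\rho_0(g_0)|\Lambda|\big)\longrightarrow\Omega(\lambda).
\]
Under the plus boundary condition at $\Delta_c$, Lemma \ref{l:additive} below shows that the moment generating function of $n^{-3/2}(N_0-\rho_0(g_0)|\Lambda|)$ tends to $1$ on all of $\R$. Its mean therefore tends to $0$ also after tilting. This proves (ii).

Finally, $\ex\int_0^1\mathbf e=\sqrt{\pi/8}$, and the formula of Darling and Louchard (see \cite{Jan07}) states that
\[
\ex\,e^{-s\int_0^1\mathbf e}=\sqrt{2\pi}\,s\sum_{i\ge1}\exp\big(-2^{-1/3}\omega_is^{2/3}\big),\qquad s>0,
\]
where $-\omega_1>-\omega_2>\cdots$ are the zeros of the Airy function. Differentiating term by term gives (iii).
\end{proof}

\section{Properties of the pure phases}\label{s:pure}

Here we collect the low temperature estimates that we need. The methods are standard; see \cite[Chapters 5 and 7]{FV17}. Distances are measured in the $\ell^\infty$ norm, and two sites at distance $1$ are called $*$-adjacent. A site \emph{touches} a set of dual edges if the closed unit square centered at the site meets that set.

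\subsection{Contours}\label{s:contours}

Given $\sigma$, draw the dual edge of each edge $uu'$ with $\sigma_u\ne\sigma_{u'}$. Let $\gamma$ be a connected component of the drawing, and let $N(\gamma)$ be the connected set of sites touching it. The increments of $\sigma$ across $\gamma$ sum to zero around every dual vertex. Hence there is a unique configuration $\ell$ which equals $\sigma$ on $N(\gamma)$ and whose drawing is $\gamma$. We call $\gamma$, together with its \emph{labeling} $\ell$, a \emph{contour} of $\sigma$. Conversely, it is a contour of every configuration equal to $\ell$ on $N(\gamma)$. We write $|\gamma|$ for its number of edges and put
\[
\|\gamma\|=\sum_{uu'}|\ell_u-\ell_{u'}|,\qquad E(\gamma)=\sum_{uu'}U(\ell_u-\ell_{u'}),
\]
so that $|\gamma|\le\|\gamma\|\le E(\gamma)$.

If $\gamma$ is finite, its \emph{type} is the value of $\ell$ at infinity, and $I(\gamma)$ is the set of sites in the bounded components of $\R^2\setminus\gamma$. At most $C^m$ contours of a given type have $\|\gamma\|=m$ and $0\in I(\gamma)$. We set
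\[
J(\gamma)=I(\gamma)\cap N(\gamma),\qquad V_i(\gamma)=\{u\in I(\gamma)\setminus N(\gamma):\ell_u=i\}.
\]
The set $J(\gamma)$ is $*$-connected and has at most $6|\gamma|$ sites. The sets $V_i(\gamma)$ are simple, and $\sum_i|\partial V_i(\gamma)|\le24|\gamma|$. For simple $V$, we have $I(\gamma)\subset V$ if and only if $J(\gamma)\subset V$.

To a contour of type $j$ we give the weight
\[
w_j(\gamma)=\exp\Big(-\beta E(\gamma)+\sum_{u\in J(\gamma)}\big(h(\ell_u)-h(j)\big)\Big)\prod_i\frac{Z^i_{V_i(\gamma)}}{Z^j_{V_i(\gamma)}}.
\]
Decomposing $Z_V^j$ according to the external contours and iterating, we obtain for simple $V$
\begin{equation}\label{e:polymer}
Z^j_V=e^{h(j)|V|}\sum_{\{\gamma_1,\dots,\gamma_p\}}\ \prod_{r=1}^pw_j(\gamma_r).
\end{equation}
The sum is over families of disjoint contours of type $j$ with $I(\gamma_r)\subset V$. The external contours have the same law in this polymer model as under $\mu_V^j$. Assumption \ref{a2} and the bounds above give
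\begin{equation}\label{e:peierls}
w_j(\gamma)\le e^{-(\beta-36)\|\gamma\|}.
\end{equation}

The cluster expansion \cite{KP86} thus applies to \eqref{e:polymer}. Grouping clusters according to the set $X=\bigcup J(\gamma)$, we get
\begin{equation}\label{e:cluster}
\log Z^j_V=h(j)|V|+\sum_{X\subset V}\Phi_j(X),\qquad|\Phi_j(X)|\le e^{-b|X|}.
\end{equation}
Here $X$ ranges over finite $*$-connected sets, $\Phi_j$ is invariant under translations and reflections, and $b=(\beta-C)/6$ with $C$ absolute. Applying Assumption \ref{a2} to large squares shows that $\psi=h(j)+\sum_{X\ni0}\Phi_j(X)/|X|$ does not depend on $j$. We can therefore rewrite \eqref{e:cluster} as
\begin{equation}\label{e:surface}
\log Z^j_V=\psi|V|-\sum_{u\in V}\ \sum_{X\ni u,\ X\not\subset V}\frac{\Phi_j(X)}{|X|}.
\end{equation}

\subsection{Defects and additive functionals}

By a \emph{pure measure} we mean $\mu_V^j$ with $V$ simple, where either the field is $h$, or $V\subset\Lambda_n$ and the field is within $1/n$ of $h$. In the second case $|I(\gamma)|\le n|\gamma|/2$, so the change of field multiplies $w_j(\gamma)$ by at most $e^{|\gamma|}$. Under a pure measure, the probability that given distinct contours $\gamma_1,\dots,\gamma_p$ are all external is thus at most $\prod_re^{-(\beta-37)\|\gamma_r\|}$.

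\begin{lemma}\label{l:defects}
Take finitely many independent samples of pure measures, such that no site lies in more than $k+1$ of their domains. Let $\mathcal D$ be the set of sites where some sample differs from its own boundary value. For every site $u$ and every $r\ge0$, the probability that a $*$-path in $\mathcal D$ leads from $u$ to distance at least $r$ is at most $e^{-r}/4$.
\end{lemma}

\begin{proof}
The set $\mathcal D$ is covered by the sets $I(\gamma)$, with $\gamma$ an external contour of one of the samples. On the event in question there are distinct pairs (sample, external contour) whose contours $\gamma_1,\dots,\gamma_p$ satisfy the following: $u\in I(\gamma_1)$, consecutive sets $I(\gamma_q)$ are at distance at most $1$, and $\sum_q|\gamma_q|\ge r$. At most $9|\gamma|^2$ sites are within distance $1$ of $I(\gamma)$. The probability is therefore at most $e^{-r}\sum_{p\ge1}\theta^p$, where
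\[
\theta=(k+1)\sum_{m\ge1}C^m\cdot9m^2e^me^{-(\beta-37)m}\le1/5.\qedhere
\]
\end{proof}

In particular, with probability at least $1-Cn^2e^{-\log^2n}$, all the $*$-components of $\mathcal D$ meeting $\Lambda_n$ have diameter less than $\log^2n$.

\begin{lemma}\label{l:additive}
Let $|g|\le1$. The limit $\rho_j(g)$ exists along simple sets, and $\rho_j(\one_{\{j\}})\ge3/4$. For simple $V\subset\Lambda_n$ and $|t|\le1/n$,
\[
\Big|\log\mu_V^j\Big(\exp\Big(t\sum_{u\in V}\big(g(\sigma_u)-\rho_j(g)\big)\Big)\Big)\Big|\le C|t||\partial V|+Ct^2|V|.
\]
\end{lemma}

\begin{proof}
Let $\sigma,\sigma'$ be independent samples of $\mu^j_V,\mu^j_{V'}$, with $u\in V\subset V'$. Let $K$ be the connected component of $u$ in $\{\sigma\ne\sigma'\}$. On the event $K\subset V$, exchanging $\sigma$ and $\sigma'$ on $K$ preserves the measure and changes the sign of $g(\sigma_u)-g(\sigma'_u)$. Since $K\subset\mathcal D$, Lemma \ref{l:defects} gives
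\[
|\mu_V^j(g(\sigma_u))-\mu_{V'}^j(g(\sigma_u))|\le e^{-\mathrm{dist}(u,V^c)}.
\]
So the limit exists and is translation invariant, and the mean of the sum in the statement is $O(|\partial V|)$. The bound $3/4$ is the case $r=0$ of Lemma \ref{l:defects}.

Now take $V'=V$. The same exchange changes the sign of $(g(\sigma_u)-g(\sigma'_u))(g(\sigma_{u'})-g(\sigma'_{u'}))$ unless $u'\in K$. Under any pure measure, the covariance of $g(\sigma_u)$ and $g(\sigma_{u'})$ is thus at most $Ce^{-|u-u'|}$ in absolute value. The second derivative in $t$ of the logarithm in the statement is a variance under the field $h+tg$, so it is at most $C|V|$. Taylor's formula completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t:sep}}\label{s:swap}

The proof uses an invariance principle for one wall and a swapping identity. We state them in Sections \ref{s:one} and \ref{s:swaplemma}, and combine them in Section \ref{s:proofsep}.

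\subsection{One wall}\label{s:one}

Fix $j\in\ii{1,k}$ and integers $a=a^n$ with $a/\sqrt n\to\alpha\in\R$. Let $\xi$ be a sample in $\Lambda$ with boundary condition $\eta(x,y)=j-1+\one_{y\le a}$. The drawing of $\xi$ contains two horizontal half-lines outside $\Lambda$. They belong to the same contour $\Gamma$, since the increments of a labeling sum to zero along a large circuit. Let $\ell$ be the labeling of $\Gamma$; it equals $\eta$ outside $\Lambda$. Let $\Gamma^\circ$ be the connected set formed by the edges of $\Gamma$ dual to edges meeting $\Lambda$. We define $|\Gamma^\circ|$, $\|\Gamma^\circ\|$ and $E(\Gamma^\circ)$ as for finite contours.

The sets $V_i=\{u\in\Lambda\setminus N(\Gamma):\ell_u=i\}$ are simple. Given $\ell$, the configuration $\xi$ equals $\ell$ off these sets, and its restrictions to them are independent with laws $\mu^i_{V_i}$. We put
\[
\ell^+(x)=\max\{y:\ell_{(x,y)}\ne j-1\},\qquad\ell^-(x)=\min\{y:\ell_{(x,y)}\ne j\},
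\]
and define $\varphi^{n,\pm}(x/n)=n^{-1/2}\ell^\pm(x)$, interpolating linearly. The following proposition is proved in Section \ref{s:single}.

\begin{proposition}\label{p:single}
There is $v_j>0$, not depending on $\alpha$, such that the following hold.
\begin{enumerate}[label=(\roman*)]
\item $(\varphi^{n,+},\varphi^{n,-})\Rightarrow(\varphi,\varphi)$, where $\varphi$ is a Brownian bridge from $\alpha$ to $\alpha$ with diffusion parameter $v_j$.
\item $\limsup_n\ex\exp(\lambda\|\varphi^{n,\pm}\|_\infty)<\infty$ for every $\lambda>0$.
\item $\pr(\|\Gamma^\circ\|=m)\le e^{-m}$ for all $m\ge3n/2$.
\end{enumerate}
\end{proposition}

Fix $g\in\mathcal G$ and write $\rho_i=\rho_i(g)$. For a configuration whose boundary values are $i$ at the top and $i'$ at the bottom, we define $A_n(\cdot)$ as in \eqref{e:An}, with $\rho_i,\rho_{i'}$ in place of $\rho_0,\rho_k$.

\begin{corollary}\label{c:area}
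The difference $A_n(\xi)-(\rho_j-\rho_{j-1})\int_0^1\varphi^{n,+}$ tends to $0$ in probability, and $\limsup_n\ex\,e^{\lambda|A_n(\xi)|}<\infty$ for every $\lambda>0$. If $\zeta$ has law $\mu_\Lambda^i$, then $\ex\,e^{\lambda A_n(\zeta)}\to1$ for every $\lambda\in\R$.
\end{corollary}

\begin{proof}
The last claim is immediate from Lemma \ref{l:additive}. For the others, let
\[
F_n=n^{-3/2}\sum_{u\in\Lambda}\big(g(\xi_u)-\rho_{\ell_u}\big).
\]
Both $|N(\Gamma)\cap\Lambda|$ and $\sum_i|\partial V_i|$ are at most $C(n+\|\Gamma^\circ\|)$. By Lemma \ref{l:additive}, for large $n$,
\[
\big|\log\ex[e^{\lambda F_n}\mid\ell]\big|\le C_\lambda n^{-3/2}(n+\|\Gamma^\circ\|).
\]
Part (iii) of the proposition gives $\ex\,e^{\lambda F_n}\to1$ for all $\lambda$, and so $F_n\to0$ in probability. In column $x$, the labeling equals $j-1$ above $\ell^+(x)$ and $j$ below $\ell^-(x)$. Hence
\[
\Big|A_n(\xi)-F_n-(\rho_j-\rho_{j-1})\int_0^1\varphi^{n,+}\Big|\le C\|\varphi^{n,+}-\varphi^{n,-}\|_\infty+o(1),
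\]
and we conclude by parts (i) and (ii).
\end{proof}

\subsection{Cluster swapping}\label{s:swaplemma}

The next lemma is a version of the construction in \cite[Chapter 8]{She05}. Given two configurations, a \emph{disagreement path} is a path along edges meeting $\Lambda$, at all of whose sites the two configurations differ.

\begin{lemma}\label{l:swap}
Let $\eta\le\eta'$ be boundary conditions, and split $\{u\in\Lambda^c:\eta_u<\eta'_u\}$ into two sets $\mathsf B$ and $\mathsf T$. Let $\tilde\eta,\tilde\eta'$ be obtained by exchanging $\eta$ and $\eta'$ on $\mathsf B$. Let $\sigma,\sigma'$ be independent samples of $\mu_\Lambda^\eta,\mu_\Lambda^{\eta'}$. Using extra randomness, one can define an event of positive probability, called acceptance, and on it a set $K$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Conditionally on acceptance, the pair obtained by exchanging $\sigma$ and $\sigma'$ on $K$ has law $\mu_\Lambda^{\tilde\eta}\otimes\mu_\Lambda^{\tilde\eta'}$.
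\item If no disagreement path joins $\mathsf B$ to $\mathsf T$, then acceptance occurs, and $K$ consists of $\mathsf B$ and the sites joined to it by disagreement paths.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=\min(\sigma,\sigma')$ and $M=\max(\sigma,\sigma')$, and let $\varsigma_u=\mathrm{sign}(\sigma'_u-\sigma_u)$ at the sites of disagreement. For an edge $e=uu'$ meeting $\Lambda$, set
\[
p_e=e^{-\beta U(M_u-M_{u'})-\beta U(m_u-m_{u'})},\qquad q_e=e^{-\beta U(M_u-m_{u'})-\beta U(m_u-M_{u'})}.
\]
By \eqref{e:convex} we have $p_e\ge q_e$, with equality if $\sigma$ and $\sigma'$ agree at $u$ or $u'$. The edge contributes the factor $q_e+(p_e-q_e)\one_{\varsigma_u=\varsigma_{u'}}$ to the product measure. We expand the product of these factors, calling $e$ open if the second term is chosen. This gives a joint law of $(\sigma,\sigma')$ and a set $\omega$ of open edges. It is supported on triples for which $\varsigma$ is constant on the clusters of $\omega$, and the weight of such a triple depends only on $(m,M,\omega)$.

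We accept if $\omega$ does not connect $\mathsf B$ to $\mathsf T$. In the situation of (ii) we define $K$ as stated there. Otherwise we let $K$ be the union of the clusters of $\omega$ which meet $\mathsf B$, including isolated sites of $\mathsf B$. In both cases $K$ is determined by $(m,M,\omega)$, is a union of clusters, contains $\mathsf B$ and avoids $\mathsf T$.

The same expansion applies to $(\tilde\eta,\tilde\eta')$. There $\varsigma=-1$ on $\mathsf B$ and $\varsigma=+1$ on $\mathsf T$, so $\omega$ never connects these two sets. Changing the sign of $\varsigma$ on $K$ is thus a weight-preserving bijection from the accepted triples for $(\eta,\eta')$ onto all the triples for $(\tilde\eta,\tilde\eta')$. This proves (i).
\end{proof}

\subsection{Merging the walls}\label{s:proofsep}

We now prove Theorem \ref{t:sep}. We drop the superscript from $a^n$ and divide the argument into five steps.

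\step1 We construct the rejection sampler. Let $\xi^1,\dots,\xi^k$ be independent, where $\xi^j$ has boundary condition $j-1+\one_{y\le a_j}$. Write $\ell^j$ and $\varphi_j^{n,\pm}$ for the associated objects from Section \ref{s:one}. Put $\sigma^1=\xi^1$. For $j=2,\dots,k$ in turn, apply Lemma \ref{l:swap} to the pair $(\sigma^{j-1},\xi^j)$ with
\[
\mathsf B=\{(x,y)\in\Lambda^c:y\le a_j\},\qquad\mathsf T=\{(x,y)\in\Lambda^c:y>a_{j-1}\}.
\]
We stop in case of rejection, and otherwise call the resulting pair $(\sigma^j,\zeta^j)$. Let $\mathsf E_j$ be the event that stages $2,\dots,j$ are all accepted. By induction, conditionally on $\mathsf E_j$,
\begin{equation}\label{e:laws}
\sigma^j\text{ has law }\mu_\Lambda^{\eta[a_1,\dots,a_j]},\qquad\zeta^j\text{ has law }\mu_\Lambda^{j-1}.
\end{equation}

By Proposition \ref{p:single} and the Skorohod representation theorem, we may assume that almost surely $\varphi_j^{n,\pm}\to\varphi_j$ uniformly. Here the $\varphi_j$ are independent Brownian bridges from $\alpha_j$ to $\alpha_j$. Let $\mathcal D=\bigcup_j\{\xi^j\ne\ell^j\}\subset\Lambda$. We apply Lemma \ref{l:defects} to $\mathcal D$, conditionally on the $\ell^j$, and also to each $\zeta^j$, using \eqref{e:laws}. By the Borel--Cantelli lemma, almost surely the following hold for all large $n$.
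\begin{enumerate}[label=(\alph*)]
\item All the $*$-components of $\mathcal D$ have diameter less than $\log^2n$.
\item For each $j\ge2$, if $\mathsf E_j$ occurs, then all the $*$-components of $\{\zeta^j\ne j-1\}$ have diameter less than $\log^2n$.
\end{enumerate}
In Steps 2--4 we fix an outcome with these properties.

\step2 A \emph{crossing} is a self-avoiding path from $\{0\}\times\Z$ to $\{n\}\times\Z$ which avoids $\mathcal D$ and, apart from its endpoints, lies in $\Lambda$. When we compare a site $(x,y)$ with a function on $[0,1]$, we identify it with the point $(x/n,y/\sqrt n)$.

For every continuous $c:[0,1]\to\R$ and $\delta>0$, and all large $n$, there is a crossing which stays at vertical distance less than $\delta$ from the graph of $c$. Otherwise, by planar duality, a $*$-path in $\mathcal D$ would traverse this tube from its upper to its lower side. By (a) and the uniform continuity of $c$, this is impossible for large $n$.

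We also note the following consequence of the definitions. For fixed $\delta>0$ and large $n$, at the sites of any crossing,
\begin{equation}\label{e:xi}
\xi^j=j-1\ \text{ above }\varphi_j+\delta,\qquad\xi^j=j\ \text{ below }\varphi_j-\delta.
\end{equation}

\step3 In this step we show that ordered walls are accepted. Suppose that $\varphi_1>\dots>\varphi_j$ on $[0,1]$. For $\delta>0$ define $j+1$ zones as follows. Zone $0$ is the region above $\varphi_1+\delta$, zone $j$ is the region below $\varphi_j-\delta$, and for $0<i<j$ zone $i$ is the region between $\varphi_{i+1}+\delta$ and $\varphi_i-\delta$. We claim that for every small $\delta$ and all large $n$,
\begin{equation}\label{e:zones}
\mathsf E_j\text{ occurs, and }\sigma^j=i\text{ on every crossing contained in zone }i.
\end{equation}

For $j=1$ this is \eqref{e:xi}. Assume it for $j-1$. By Step 2 there is a crossing $\pi$ in zone $j-1$. On every crossing in this zone we have $\sigma^{j-1}=\xi^j=j-1$, and hence $\sigma^j=j-1$ whatever $K$ is. The endpoints of $\pi$ have heights between $a_j$ and $a_{j-1}$. So $\pi$, extended by two horizontal half-lines, separates $\mathsf B$ from $\mathsf T$ and consists of sites of agreement. By Lemma \ref{l:swap}(ii), stage $j$ is accepted and $K$ lies below $\pi$.

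A crossing in a zone $i\le j-2$ lies above $\pi$, so on it $\sigma^j=\sigma^{j-1}=i$. On a crossing in zone $j$ we have $\sigma^{j-1}=j-1$ and $\xi^j=j$. Such a crossing is a disagreement path starting in $\mathsf B$. It is therefore contained in $K$, and $\sigma^j=j$ on it. This proves \eqref{e:zones}.

Let $\mathsf O$ be the event that $\varphi_1>\dots>\varphi_k$ on $[0,1]$. On $\mathsf O$ we can now locate the envelopes of $\sigma^k$. For small $\delta$, take crossings $\pi^\pm$ within $\delta$ of $\varphi_j\pm2\delta$, and extend them by horizontal half-lines. Then $\sigma^k=j-1$ on $\pi^+$ and $\sigma^k=j$ on $\pi^-$. A path from $\Lambda^c$ on which $\sigma^k\ge j$ starts below $\pi^+$ and cannot cross it, while $\pi^-$ is itself such a path and visits every column. Hence $L_j^+(x)$ lies between the lowest site of $\pi^-$ and the highest site of $\pi^+$ in column $x$. The same is true of $L_j^-(x)$, by the symmetric argument. It follows that on $\mathsf O$,
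\begin{equation}\label{e:env}
f^{n,\pm}(\sigma^k)\longrightarrow(\varphi_1,\dots,\varphi_k)\quad\text{uniformly}.
\end{equation}

\step4 In this step we show that crossing walls are rejected. Suppose $\mathsf O$ fails, and let $j$ be the first index for which $\varphi_{j-1}>\varphi_j$ fails somewhere. The minimum of the bridge $\varphi_{j-1}-\varphi_j$ has no atom at $0$. Discarding a null set, we may thus assume that $\varphi_j(t)>\varphi_{j-1}(t)+5\delta$ for some $t\in(0,1)$ and $\delta>0$.

We decrease $\delta$ if necessary and take a crossing within $\delta$ of $\varphi_{j-1}+2\delta$. It lies in zone $j-2$, so $\sigma^{j-1}=j-2$ on it by \eqref{e:zones}. Over a fixed time interval around $t$ it lies below $\varphi_j-\delta$, and there $\xi^j=j$ by \eqref{e:xi}. We have found a path of diameter of order $n$ on which neither $\sigma^{j-1}$ nor $\xi^j$ equals $j-1$. If stage $j$ were accepted, then $\zeta^j$ would differ from $j-1$ along this path, because at each site it equals one of these two configurations. This contradicts (b). So $\mathsf E_j$ fails for all large $n$. Together with Step 3, this gives
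\begin{equation}\label{e:accept}
\one_{\mathsf E_k}\longrightarrow\one_{\mathsf O}\quad\text{almost surely}.
\end{equation}

\step5 It remains to treat $A_n$. Each stage only permutes the two spins at a site, so on $\mathsf E_k$,
\begin{equation}\label{e:sum}
A_n(\sigma^k)=\sum_{j=1}^kA_n(\xi^j)-\sum_{j=2}^kA_n(\zeta^j).
\end{equation}
The centering constants on the two sides agree, as one checks separately for $y>0$ and $y\le0$. By \eqref{e:laws} and Corollary \ref{c:area}, $\one_{\mathsf E_k}\big(A_n(\sigma^k)-\mathcal A(g,\varphi)\big)\to0$ in probability, where $\varphi=(\varphi_1,\dots,\varphi_k)$. Combining this with \eqref{e:env} and \eqref{e:accept}, we get for bounded continuous $F$
\[
\ex\big[F(X_n(\sigma^k))\mid\mathsf E_k\big]\longrightarrow\ex\big[F(X(\varphi))\mid\mathsf O\big].
\]
Here we used that $\pr(\mathsf O)>0$. By \eqref{e:laws}, this is the convergence asserted in Theorem \ref{t:sep}. The exponential moment bound follows from \eqref{e:sum}, H\"older's inequality and Corollary \ref{c:area}, since $\pr(\mathsf E_k)$ stays bounded away from $0$. \qed

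\section{The invariance principle for one wall}\label{s:single}

In this section we prove Proposition \ref{p:single}, in the notation of Section \ref{s:one}. We write the wall as a sequence of independent pieces, following \cite{Gal72,Hig79}. To make the weights positive we use a device from \cite{DKS92,IST15}. We assume that $n$ is large, so that $|a|\le n/4$.

\step1 We compute the law of $\ell$. Its weight is
\[
\exp\Big(-\beta E(\Gamma^\circ)+\sum_{u\in N(\Gamma)\cap\Lambda}h(\ell_u)\Big)\prod_iZ^i_{V_i}.
\]
A $*$-connected set avoiding $N(\Gamma)$ has a constant label. So for $u\in V_i$ and $X\ni u$, we have $X\subset V_i$ if and only if $X\subset\Lambda$ and $X\cap N(\Gamma)=\varnothing$. By \eqref{e:surface} and the definition of $\psi$, the logarithm of the weight equals
\[
\psi|\Lambda|-\beta E(\Gamma^\circ)-\sum_{X:\ X\not\subset\Lambda\text{ or }X\cap N(\Gamma)\ne\varnothing}\ \frac1{|X|}\sum_{u\in X\cap\Lambda}\Phi_{\ell_u}(X).
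\]

For each $X$ and $u\in X$, fix once and for all a $*$-path in $X$ which starts at $u$ and visits all of $X$. If $X\not\subset\Lambda$, let $z(u,X)$ be its first site outside $\Lambda$. Define
\[
\Psi(X,\ell)=-\frac1{|X|}\sum_{u\in X\cap\Lambda}\Big(\Phi_{\ell_u}(X)-\one_{X\not\subset\Lambda}\,\Phi_{\eta_{z(u,X)}}(X)\Big).
\]
The terms that we have subtracted do not depend on $\ell$. Write $X\sim\Gamma^\circ$ if some site of $X$ touches $\Gamma^\circ$. A site of $\Lambda$ which touches $\Gamma$ also touches $\Gamma^\circ$. Thus if $X\not\subset\Lambda$ and $X\not\sim\Gamma^\circ$, then $\ell_u=\eta_{z(u,X)}$ for $u\in X\cap\Lambda$, and $\Psi(X,\ell)=0$. We conclude that
\begin{equation}\label{e:law}
\pr(\ell)\propto\exp\Big(-\beta E(\Gamma^\circ)+\sum_{X\sim\Gamma^\circ}\Psi(X,\ell)\Big),\qquad|\Psi(X,\ell)|\le2e^{-b|X|}.
\end{equation}

Let $\kappa=\sum_{X\sim e}2e^{-b|X|}$, which is the same for all dual edges $e$ and is at most $1$. The sum in \eqref{e:law} is at most $\kappa|\Gamma^\circ|$ in absolute value. There are at most $C^m$ labelings with $\|\Gamma^\circ\|=m$. Comparing with the flat wall gives
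\[
\pr(\|\Gamma^\circ\|=m)\le C^me^{-(\beta-1)m+(\beta+1)n},
\]
which proves (iii).

Now replace $\Lambda$ by the strip $\ii{1,n-1}\times\Z$ in the definition of $\Psi$, and allow $\ell$ to differ from $\eta$ at any finite set of sites in the strip. Then \eqref{e:law} defines a second probability measure, which also satisfies (iii). If $\|\Gamma^\circ\|<3n/2$, the wall stays within distance $n/2+1$ of height $a$. The two exponents then differ only through sets with $|X|\ge n/5$, and so by $o(1)$ uniformly. On this event the two laws therefore agree up to a factor $1+o(1)$. The complementary event has probability $O(e^{-n})$, and in the box $\|\varphi^{n,\pm}\|_\infty\le2\sqrt n$. It thus suffices to prove (i) and (ii) in the strip. There we can translate vertically and assume that $a=0$.

\step2 We cut the wall into pieces. Let $m(X)\le12|X|$ be the number of edges of $\Gamma^\circ$ touched by $X$. For $X\sim\Gamma^\circ$ put
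\[
\chi(X,\ell)=\exp\big(\Psi(X,\ell)+2e^{-b|X|}m(X)\big)-1\in[0,e^{-b|X|/2}].
\]
The weight in \eqref{e:law} equals $e^{-\beta E(\Gamma^\circ)-\kappa|\Gamma^\circ|}\prod_{X\sim\Gamma^\circ}(1+\chi(X,\ell))$. Expanding the product, we see that $\ell$ is a marginal of a pair $(\ell,\mathcal X)$. Here $\mathcal X$ is a finite family of sets touching $\Gamma^\circ$, and the pair has weight
\begin{equation}\label{e:decorated}
e^{-\beta E(\Gamma^\circ)-\kappa|\Gamma^\circ|}\prod_{X\in\mathcal X}\chi(X,\ell).
\end{equation}

We call $x\in\ii{1,n-1}$ a \emph{cut} if exactly one edge of $\Gamma$ crosses the line $\{x\}\times\R$ and no set of $\mathcal X$ meets that line. The labeling in such a column is a single step from $j$ to $j-1$. If there are cuts, they divide $(\ell,\mathcal X)$ into a left piece, a sequence of middle pieces, and a right piece. The piece between consecutive cuts $x<x'$ contains the edges with midpoint abscissa in $(x,x']$ and the sets of $\mathcal X$ lying between the two cuts. The end pieces are defined in the same way. If there is no cut, we regard the whole pair as a single piece.

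For a piece $\omega$, let $T(\omega)$ be the number of columns of the strip in its range of abscissas, and $D(\omega)$ its vertical displacement. Let $s(\omega)=\|\omega\|+\sum_X|X|$ be its size, where $\|\omega\|$ is its contribution to $\|\Gamma^\circ\|$. The weight \eqref{e:decorated} is a product of weights $W(\omega)$ of the pieces, and $\Gamma$ is connected exactly when each piece is. The sets $X$ in a middle piece lie inside the strip. The weights of middle pieces are therefore translation invariant and independent of $n$. They are also invariant under the left--right reflection, which sends $(T,D)$ to $(T,-D)$.

Each column contributes at least $1$ to $\|\omega\|$. A column which is not a cut either contributes at least $3$ or meets a set of $\mathcal X$. Hence the excess $r(\omega)=s(\omega)-T(\omega)$ satisfies $T\le r+1$ and $s\le2r+1$, and
\[
e^{(\beta+\kappa)T(\omega)}W(\omega)\le e^{-b\,r(\omega)/2}.
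\]
There are at most $C^s$ pieces of size $s$ with a given starting point. For each kind of piece it follows that
\begin{equation}\label{e:tails}
\sum_{\omega:\ r(\omega)\ge1}e^{(\beta+\kappa)T(\omega)}W(\omega)\,e^{2s(\omega)}\le\frac14.
\end{equation}
The only middle piece with $r=0$ is the flat one, for which $T=1$ and $e^{\beta+\kappa}W=1$. So there is $z_0\in(1/2,1]$ such that
\[
p(\omega)=(z_0e^{\beta+\kappa})^{T(\omega)}W(\omega)
\]
is a probability measure on middle pieces, and $\sum p(\omega)e^{2s(\omega)}<\infty$. We normalize the other pieces in the same way. Since the total of $T$ is always $n-1$, this does not change the law of $(\ell,\mathcal X)$.

\step3 We prove a local limit theorem. Let $\omega_1,\omega_2,\dots$ be independent with law $p$, and let $(H_i,Y_i)$ be the partial sums of $(T,D)$. Put
\[
G(m,y)=\sum_{i\ge0}\pr(H_i=m,\ Y_i=y),\qquad v_j=\frac{\ex[D^2]}{\ex[T]}.
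\]
The function $F(z,\theta)=\ex[z^Te^{\mathrm i\theta D}]$ is analytic for $|z|<e$ and $|\mathrm{Im}\,\theta|<1$, and
\[
\sum_{m,y}G(m,y)z^me^{\mathrm i\theta y}=\frac1{1-F(z,\theta)}\qquad(|z|<1,\ \theta\in\R).
\]
Both $(1,0)$ and $(1,1)$ are possible values of $(T,D)$. So $v_j>0$, and the only solution of $F=1$ with $|z|\le1$ and $\theta\in[-\pi,\pi]$ is $(1,0)$. Since $D$ is symmetric, for small $\theta$ there is a simple root $z(\theta)=1+v_j\theta^2/2+O(\theta^4)$. By Cauchy's formula, $\sum_yG(m,y)e^{\mathrm i\theta y}$ equals $z(\theta)^{-m-1}/\partial_zF(z(\theta),\theta)$ for small $\theta$ and $0$ for the other $\theta$, up to errors which are exponentially small in $m$. Fourier inversion gives, uniformly in $y$,
\begin{equation}\label{e:LLT}
\sqrt m\,G(m,y)=\frac{e^{-y^2/(2v_jm)}}{\ex[T]\sqrt{2\pi v_j}}+o(1).
\end{equation}

\step4 We complete the proof. Taking flat end pieces in \eqref{e:LLT} shows that the total normalized weight is at least $cn^{-1/2}$ for some $c>0$. By \eqref{e:tails}, the pairs without a cut contribute $O(e^{-n})$, even after multiplication by $e^{s}$. We may thus ignore them in (i) and (ii).

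The remaining pairs can be sampled as follows. Choose the two end pieces and $\omega_1,\dots,\omega_n$ independently. Then condition on the event that, for some $i$, the left piece, $\omega_1,\dots,\omega_i$ and the right piece have total displacement $(n-1,0)$. This event has probability at least $c'n^{-1/2}$, for some $c'>0$. Let $\mathsf G$ be the event that all the pieces used have size less than $\log^2n$. Before conditioning, $\pr(\mathsf G^c)\le Cne^{-2\log^2n}$. Moreover, $\|\varphi^{n,\pm}\|_\infty$ is at most $n^{-1/2}$ times the sum of $\max_{i\le n}|Y_i|$ and three times the largest size. Before conditioning, this bound has bounded exponential moments, by Doob's inequality. By the Cauchy--Schwarz inequality, the contribution of $\mathsf G^c$ to the conditioned expectation in (ii) tends to $0$, and so does its conditioned probability.

On $\mathsf G$, the envelopes $\ell^\pm$ are within $O(\log^2n)$ of the linear interpolation of the heights at the cuts. Fix end pieces of size less than $\log^2n$. The middle pieces then form the walk $(H_i,Y_i)$ conditioned to visit a point $(m,y)$, where $m=n-O(\log^2n)$ and $y=O(\log^2n)$. For $t<1$ let $\nu$ be the first index with $H_\nu\ge tn$. On the event that the first $\nu$ pieces have size less than $\log^2n$, their conditioned law has density
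\[
\frac{G(m-H_\nu,\,y-Y_\nu)}{G(m,y)}=\frac1{\sqrt{1-t}}\exp\Big(-\frac{Y_\nu^2}{2v_j(1-t)n}\Big)+o(1)
\]
with respect to their unconditioned law, by \eqref{e:LLT}. The error is uniform, so the density is bounded.

By Donsker's theorem and the law of large numbers for $H_i$, the unconditioned interpolated walk converges under diffusive scaling to a Brownian motion with diffusion parameter $v_j$. The limit of the density above is the density of the bridge with respect to this Brownian motion on $[0,t]$. So the conditioned walk converges to the bridge on $[0,t]$. The boundedness of the density also gives bounded exponential moments for its rescaled maximum there, on $\mathsf G$. Reversing the order of the pieces preserves the conditioned law, so the same conclusions hold on $[1-t,1]$. Taking $t=2/3$ gives tightness on $[0,1]$ and (ii), and letting $t\to1$ identifies the limit in (i). \qed

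\section*{Appendix}

Here we show that Assumption \ref{a2} can be satisfied when $S$ is finite and $\beta$ is large. The argument is that of Pirogov and Sinai \cite{PS75}, with the truncation of Zahradn\'ik \cite{Zah84}.

\step1 We prove existence. For $h\in[-1,1]^S$, replace $w_j(\gamma)$ by $\min(w_j(\gamma),e^{-(\beta-36)\|\gamma\|})$ in \eqref{e:polymer}. Let $\hat Z_V^j$ and $\hat\Phi_j$ be the resulting partition functions and cluster weights. The functions $\delta_j(h)=\sum_{X\ni0}\hat\Phi_j(X)/|X|$ are continuous and bounded by $1$. By Brouwer's theorem there is $h$ with $h(j)=-\delta_j(h)$ for all $j$. For this $h$, formula \eqref{e:surface} holds for $\hat Z_V^j$ with $\psi=0$, and so
\[
|\log\hat Z^j_V|\le|\partial V|/2\qquad\text{for all }j\text{ and all simple }V.
\]

We claim that $\hat Z_V^j=Z_V^j$, which gives Assumption \ref{a2}. We use induction on $|V|$. If $I(\gamma)\subset V$, the sets $V_i(\gamma)$ are strictly smaller than $V$. They thus satisfy the inequality in Assumption \ref{a2}, and \eqref{e:peierls} holds for $\gamma$. So the truncation has no effect in $V$, and the claim follows.

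If $S=\ii{0,k}$, the map $h\mapsto-\delta(h)$ preserves the convex set of fields with $h(j)=h(k-j)$ for all $j$. The fixed point can therefore be chosen in this set.

\step2 We prove uniqueness. Suppose $h$ and $h'$ both satisfy Assumption \ref{a2}, and let $g=h'-h$. The pure phases are translation invariant Gibbs measures, so convexity of the pressure gives $\rho'_i(g)\ge\rho_j(g)$ for all $i,j$. Here $\rho'_i$ refers to the field $h'$. Choose $i$ minimizing $g$ and $j$ maximizing $g$. By Lemma \ref{l:additive},
\[
\tfrac34\min g+\tfrac14\max g\ \ge\ \rho'_i(g)\ \ge\ \rho_j(g)\ \ge\ \tfrac34\max g+\tfrac14\min g.
\]
Hence $g$ is constant. \qed

\begin{thebibliography}{DMMR88}

\bibitem[BL76]{BL76} H.~J. Brascamp and E.~H. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22 (1976).

\bibitem[BL87]{BL87} J.~Bricmont and J.~L. Lebowitz. Wetting in Potts and Blume--Capel models. \emph{J. Stat. Phys.} 46 (1987).

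\bibitem[DAl24]{DAl24} L.~D'Alimonte. Entropic repulsion and scaling limit for a finite number of non-intersecting subcritical FK interfaces. \emph{Electron. J. Probab.} 29 (2024).

\bibitem[DMMR88]{DMMR88} J.~De Coninck, A.~Messager, S.~Miracle-Sol\'e and J.~Ruiz. A study of perfect wetting for Potts and Blume--Capel models with correlation inequalities. \emph{J. Stat. Phys.} 52 (1988).

\bibitem[DS14]{DS14} G.~Delfino and A.~Squarcini. Exact theory of intermediate phases in two dimensions. \emph{Ann. Physics} 342 (2014).

\bibitem[DFF+21]{Ber21} E.~Dimitrov, X.~Fang, L.~Fesser, C.~Serio, C.~Teitler, A.~Wang and W.~Zhu. Tightness of Bernoulli Gibbsian line ensembles. \emph{Electron. J. Probab.} 26 (2021).

\bibitem[DGO25]{DGO25} M.~Dober, A.~Glazman and S.~Ott. Discontinuous transition in 2D Potts: I. Order-disorder interface convergence. arXiv:2502.04129.

\bibitem[DGO26]{DGO26} M.~Dober, A.~Glazman and S.~Ott. Discontinuous transition in 2D Potts: II. Wetting and Brownian watermelon. arXiv:2604.21669.

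\bibitem[DKS92]{DKS92} R.~Dobrushin, R.~Koteck\'y and S.~Shlosman. \emph{Wulff Construction: A Global Shape from Local Interaction}. American Mathematical Society, 1992.

\bibitem[DIM77]{DIM77} R.~Durrett, D.~Iglehart and D.~Miller. Weak convergence to Brownian meander and Brownian excursion. \emph{Ann. Probab.} 5 (1977).

\bibitem[Fis84]{Fis84} M.~E. Fisher. Walks, walls, wetting, and melting. \emph{J. Stat. Phys.} 34 (1984).

\bibitem[FV17]{FV17} S.~Friedli and Y.~Velenik. \emph{Statistical Mechanics of Lattice Systems}. Cambridge University Press, 2017.

\bibitem[Gal72]{Gal72} G.~Gallavotti. The phase separation line in the two-dimensional Ising model. \emph{Comm. Math. Phys.} 27 (1972).

\bibitem[Hig79]{Hig79} Y.~Higuchi. On some limit theorems related to the phase separation line in the two-dimensional Ising model. \emph{Z. Wahrsch. Verw. Gebiete} 50 (1979).

\bibitem[Hol74]{Hol74} R.~Holley. Remarks on the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974).

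\bibitem[HK02]{HK02} O.~Hryniv and R.~Koteck\'y. Surface tension and the Ornstein--Zernike behaviour for the 2D Blume--Capel model. \emph{J. Stat. Phys.} 106 (2002).

\bibitem[IOVW20]{IOVW20} D.~Ioffe, S.~Ott, Y.~Velenik and V.~Wachtel. Invariance principle for a Potts interface along a wall. \emph{J. Stat. Phys.} 180 (2020).

\bibitem[IST15]{IST15} D.~Ioffe, S.~Shlosman and F.~L. Toninelli. Interaction versus entropic repulsion for low temperature Ising polymers. \emph{J. Stat. Phys.} 158 (2015).

\bibitem[Jan07]{Jan07} S.~Janson. Brownian excursion area, Wright's constants in graph enumeration, and other Brownian areas. \emph{Probab. Surv.} 4 (2007).

\bibitem[KP86]{KP86} R.~Koteck\'y and D.~Preiss. Cluster expansion for abstract polymer models. \emph{Comm. Math. Phys.} 103 (1986).

\bibitem[PS75]{PS75} S.~A. Pirogov and Ya.~G. Sinai. Phase diagrams of classical lattice systems. \emph{Theoret. and Math. Phys.} 25 (1975).

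\bibitem[Pre74]{Pre74} C.~J. Preston. A generalization of the FKG inequalities. \emph{Comm. Math. Phys.} 36 (1974).

\bibitem[SHK84]{SHK84} W.~Selke, D.~A. Huse and D.~M. Kroll. Interfacial adsorption in the two-dimensional Blume--Capel model. \emph{J. Phys. A} 17 (1984).

\bibitem[SY83]{SY83} W.~Selke and J.~Yeomans. Interface properties of the two-dimensional Blume--Capel model. \emph{J. Phys. A} 16 (1983).

\bibitem[Ser23]{Ser23} C.~Serio. Tightness of discrete Gibbsian line ensembles. \emph{Stochastic Process. Appl.} 159 (2023).

\bibitem[She05]{She05} S.~Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).

\bibitem[vdB93]{vdB93} J.~van den Berg. A uniqueness condition for Gibbs measures, with application to the 2-dimensional Ising antiferromagnet. \emph{Comm. Math. Phys.} 152 (1993).

\bibitem[Zah84]{Zah84} M.~Zahradn\'ik. An alternate version of Pirogov--Sinai theory. \emph{Comm. Math. Phys.} 93 (1984).

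\end{thebibliography}

\end{document}
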